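\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Defocusing blow-up with fractional Laplacian]
{Finite time blow-up for the defocusing second order evolution equation with fractional Laplacian and damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the real scalar equation
$\partial_t^2u+b\partial_tu+(-\Delta)^{\sigma/2}u+u^p=0$
has smooth solutions which blow up in finite time, although its energy is positive and non-increasing.
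This holds for every $0<\sigma\le1$, every $b\ge0$, every dimension $n\ge14$ and all large odd $p$, with compactly supported data.
The recent constructions for $\sigma=2$ take place in a light cone, which is not available here.
Instead we build an infinite sequence of focusing free waves, each radiated from the highest crests of the preceding one.
The sequence closes thanks to a hidden symmetry of the adjoint representation of $G_2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Small Data Problem}
We study the Cauchy problem
\begin{equation}\label{eq:1.1}
\begin{cases}
\partial_t^2u+b\partial_tu+(-\Delta)^{\sigma/2}u+u^p=0,&(t,x)\in[0,T)\times\R^n,\\
u(0,x)=u_0(x),\quad \partial_tu(0,x)=u_1(x),&x\in\R^n,
\end{cases}
\end{equation}
where $u$ is real valued, $\sigma>0$, $b\ge0$, and $p\ge3$ is odd.
For $b=1$, Karch \cite{Kar} showed that linear solutions behave like the fractional heat kernel.
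Chen, Fan and Zhang \cite{CFZ} obtained small global solutions of the semilinear problem for $n\le2$.
Fujiwara, Ikeda and Wakasugi \cite{FIW} treated all dimensions.
In weighted Sobolev spaces they proved local well-posedness, a blow-up alternative, and global existence for small data.
The sign of the nonlinearity plays no role in these results.

\subsection{Large Data Problem}
The sign in \eqref{eq:1.1} is the defocusing one, so the energy
\[
\int_{\R^n}\Big(\frac12|\partial_tu|^2+\frac12|(-\Delta)^{\sigma/4}u|^2+\frac{u^{p+1}}{p+1}\Big)dx
\]
does not increase. The basic question is whether every smooth solution is then global.

For $\sigma=2$ and $b=0$, the positive results reach the energy-critical power (see \cite{Gr,SS}).
The supercritical case is a well-known problem, recorded by Bourgain \cite{Bo}.
Tao \cite{Ta} found blow-up for systems with a specially chosen potential.
After the work of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} on the Schr\"odinger equation,
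Shao, Wei and Zhang \cite{SWZ1} obtained blow-up of complex valued waves.
Real valued examples were found only recently.
Cadiot, Ionescu and Palasek \cite{CIP} gave a computer-assisted proof for $p=3,5,7$ in dimensions $n\ge9,7,6$, respectively.
Shao, Wei and Zhang \cite{SWZ2} treated $n\ge4$ and large odd $p$.
These two papers are the closest to ours.
Both start from a self-similar or discretely self-similar profile in a backward light cone, and both use the finite speed of propagation.

For $\sigma<2$ the equation is nonlocal, and the group velocity tends to infinity at low frequencies and to zero at high frequencies.
We know of no blow-up result for \eqref{eq:1.1} in this range, for any $n$, $p$ or $b\ge0$.
For the defocusing fractional Schr\"odinger equation, Klein and Sparber \cite{KS} gave numerical evidence of singularities.

Our aim is to prove blow-up for all $0<\sigma\le1$. We outline the idea.
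When $p$ is large, $u^p$ is concentrated within a distance of order $p^{-1/2}$ of the set where $|u|$ is largest.
It therefore radiates waves whose frequency is higher by a factor of order $p^{1/2}$.
If this set is a submanifold of a sphere and its dimension is sufficiently larger than $n/2$, the radiation focuses at the center with a large gain in amplitude.
A weak interaction then produces a new wave which is higher and smaller than the old one.

To repeat the process, the new wave must peak on a set of the same kind. This fails for radial waves, which peak at the origin.
We use a symmetry class on $\R^{14}$ in which all functions vanish at the origin and the focused wave peaks on ten-dimensional orbits.
The remaining difficulty is that unrelated crests may have almost the same height.
We avoid this by alternating between a single crest and a regular cluster of crests.

Blow-up through infinitely many stages, each preparing the next, is used in fluid dynamics in \cite{TaNS,CM}.
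Large powers are also used, for self-similar constructions, in \cite{SWZ2,OA}.

\subsection{Notation and basic notions}
We fix $0<\sigma\le1$ and $n=14+d\ge14$, and write $x=(z,y)\in\R^{14}\times\R^d$. We set
\begin{gather*}
\alpha=\frac\sigma2,\qquad \nu=\frac{1-\alpha}{\alpha},\qquad K=100n,\\
\mu=\sqrt p,\qquad N=\mu^\alpha,\qquad \ell=\log\mu,\qquad \kappa=\mu^{\alpha-2},\qquad \varepsilon=\mu^{-1+\alpha/2}.
\end{gather*}
The positive constants $c,C$ depend only on $n$ and $\sigma$, and $A\asymp B$ means $cB\le A\le CB$.
The symbol $o(1)$ refers to $p\to\infty$ and is uniform in all other parameters.

Let $D=(-\Delta)^{1/2}$. A \emph{free wave} is a solution of $\partial_t^2V+D^\sigma V=0$. We put
\begin{gather*}
S(t)=D^{-\alpha}\sin(tD^\alpha),\qquad W[f](t)=-\int_{-\infty}^tS(t-t')f(t')\,dt',\\
\|g\|_X=\|g\|_{L^\infty}+\|\nabla^Kg\|_{L^2}.
\end{gather*}

For real or complex data in $H^\infty=\bigcap_kH^k$, the contraction argument gives a unique maximal solution of \eqref{eq:1.1} in $H^\infty$.
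It depends holomorphically on the data. By Moser's and Gronwall's inequalities, it continues as long as it is bounded.
We shall work with the rescaled equation
\begin{equation}\label{eq:1.2}
\partial_t^2u+b\partial_tu+D^\sigma u+\kappa u^p=0,\qquad 0\le b\le e^{-\mu}.
\end{equation}
For $\lambda\ge1$, the transformation
\begin{equation}\label{eq:1.3}
u\longmapsto\pm\lambda^{-\frac{\sigma}{p-1}}u(t_*+\lambda^{-\alpha}t,\lambda^{-1}x)
\end{equation}
preserves \eqref{eq:1.2}, with $b$ replaced by $\lambda^{-\alpha}b$.

\section{Main Results}

\begin{Theorem}[Blow-up for the defocusing equation]\label{Theorem:2.1}
Let $0<\sigma\le1$ and $n\ge14$. There exists $p_0=p_0(n,\sigma)$ with the following property.
For every odd $p\ge p_0$ and every $b\ge0$, there is a real valued $u_1\in C_c^\infty(\R^n)$ such that
the solution of \eqref{eq:1.1} with data $(0,u_1)$ has a finite maximal existence time $T$, and
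\begin{equation}\label{eq:2.1}
0<\limsup_{t\uparrow T}\,(T-t)^{\frac2{p-1}}\|u(t)\|_{L^\infty}<\infty.
\end{equation}
Moreover, for any $s<\frac n2-\frac\sigma{p-1}$, we can take $u_1$ arbitrarily small in $H^{s-\sigma/2}$ and supported in an arbitrarily small ball about the origin.
\end{Theorem}

\begin{Remark}
The choice $s=\sigma/2$ shows that the energy can be arbitrarily small.
Now let $b=1$. By \cite[Theorem 2.7]{FIW}, data which are small in the weighted version of $H^s\times H^{s-\sigma/2}$ give global solutions if $n/2<s<p$.
Theorem \ref{Theorem:2.1} shows that smallness in these spaces does not prevent singularities once $s<\frac n2-\frac\sigma{p-1}$.
\end{Remark}

\begin{Remark}
The theorem includes the undamped equation and the half Laplacian $\sigma=1$.
The range $1<\sigma<2$, the dimensions $n\le13$ and small supercritical powers are not covered, and we do not estimate $p_0$.
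\end{Remark}

\section{Fundamental estimates on a symmetry class}
\subsection{Definition of the class}
We identify $\R^{14}$ with the Lie algebra of the compact group $G_2$, which acts by the adjoint representation.
Let $(r,\theta)$ be polar coordinates on a Cartan plane $\mathfrak t$, so that the Weyl group $\mathcal W$ is generated by the reflections in the six lines $\theta\in\frac\pi6\Z$.
Each orbit meets the sector $0\le\theta\le\frac\pi6$ exactly once, and the distance between two orbits is the distance between their points in this sector.
The unit vectors $\omega_0,\omega_1$ with $\theta=0,\frac\pi6$ have ten-dimensional orbits. We denote the union of these two orbits by $\Gamma$.

Let $\Pi=r^6\sin6\theta$. Weyl's integration formula reads $\int_{\R^{14}}u=c\int_{\mathfrak t}u\Pi^2$ for invariant $u$.
Harish-Chandra's formula \cite{HC} states that, for $z,z'\in\mathfrak t$,
\begin{equation}\label{eq:3.1}
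k(z,z'):=\int_{G_2}e^{iz\cdot gz'}dg=\frac{\mathrm{const}}{\Pi(z)\Pi(z')}\sum_{w\in\mathcal W}(\det w)\,e^{iz\cdot wz'}.
\end{equation}
Hence, on invariant functions, $u\mapsto\Pi u|_{\mathfrak t\times\R^d}$ is a multiple of an $L^2$ isometry, and it intertwines the functions of $D$ on $\R^n$ with those on $\R^{2+d}$.

The reflection $\theta\mapsto\frac\pi6-\theta$ normalizes $\mathcal W$ and fixes $\Pi$. Therefore
\[
u^*(r,\theta,y):=u(r,\tfrac\pi6-\theta,y)
\]
defines an involution on invariant functions which is unitary on every $H^k$ and commutes with functions of $D$ and with powers.
We call $u$ \emph{symmetric} if it is $G_2\times O(d)$-invariant and $u^*=-u$.
Since $p$ is odd, the flow of \eqref{eq:1.2} preserves this class.
A smooth symmetric function vanishes on the six lines $\theta\in\frac\pi{12}+\frac\pi6\Z$ of $\mathfrak t$, so that
\begin{equation}\label{eq:3.2}
|u(z,y)|\le C|z|^6\|\nabla^6u\|_{L^\infty}.
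\end{equation}

The next lemma describes the shape of the focused waves. It is proved in Appendix \ref{section:A}.

\begin{Lemma}\label{Lemma:3.1}
A real multiple $\Phi$ of $k(\cdot,\omega_0)-k(\cdot,\omega_1)$ has the following properties.
It tends to zero at infinity. In $0\le\theta\le\frac\pi{12}$, the function $|\Phi|$ attains its maximum only at one point $(r_*,0)$, and $\Phi(r_*,0)=1$.
The numbers $h=-r_*^2\partial_r^2\Phi(r_*,0)$ and $h_1=-\partial_\theta^2\Phi(r_*,0)$ satisfy
\[
11<r_*<11.5,\qquad 12.9<h\le r_*^2-108,\qquad h_1>0.
\]
\end{Lemma}

We introduce the tubes
\[
\cT_j=\{\dist(z,\Gamma)\le j\ell^2\mu^{-1},\ |y|\le j\ell^2\mu^{-1/2}\},
\]
the scaled gradient $\partial_\mu=(\mu^{-1}\partial_z,\mu^{-1/2}\partial_y)$, and the norm
\[
\|g\|_{\cH}=\mu^{2+d/4}\sum_{j\le K}\|\partial_\mu^jg\|_{L^2}.
\]
Let $0\le\chi\le1$ be a smooth function of $\dist(z,\Gamma)$ and $|y|$, equal to $1$ on $\cT_1$, supported in $\cT_2$, and with bounded scaled derivatives.
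Then $\chi^*=\chi$. Since $\Gamma$ has codimension four, $\|\chi\|_\cH\le\ell^C$.

\subsection{Linear estimates}
Part (iii) below is of classical type (see \cite{Wa}).

\begin{Lemma}\label{Lemma:3.2}
{\rm(i)} $\|S(t)g\|_X+\|\partial_tS(t)g\|_X\le C\langle t\rangle^C\|g\|_X$.

{\rm(ii)} If $g$ is symmetric, then $|S(t)g(z,y)|\le C\mu^{-\alpha}|z|^{-5}\|g\|_\cH$ for all $t$.

{\rm(iii)} For $t>0$ and $x\ne0$, put $\rho=(\alpha t|x|^{-\alpha})^{1/(1-\alpha)}$. The kernel of $S(t)$ is
\[
E(t,x)=|x|^{\alpha-n}\Big\{\re\big(e^{i\nu\rho}\rho^{\frac n2-\alpha}A(\rho)\big)+O(1)\Big\},
\]
where $|\partial_\rho^j(A(\rho)-A_0)|\le C_j\langle\rho\rangle^{-1-j}$ for a constant $A_0\ne0$.
\end{Lemma}

\begin{proof}
(i) Since $S(t)=\int_0^t\cos(t'D^\alpha)dt'$, it is enough to treat $\cos(tD^\alpha)$.
Plancherel's theorem handles $\nabla^K$, and Sobolev's inequality handles the high frequencies in $L^\infty$.
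For $j\le0$, the piece of $\cos(t|\xi|^\alpha)-1$ at $|\xi|\asymp2^j$ has a kernel of $L^1$ norm at most $C2^{j\sigma}\langle t\rangle^C$, which is summable.

(ii) The function $v=\Pi S(t)g$ on $\mathfrak t\times\R^d$ vanishes where $\Pi=0$, and $|\Pi(z)|\ge c|z|^5\dist(z,\{\Pi=0\})$.
Thus $|S(t)g|\le C|z|^{-5}\|\nabla_zv\|_{L^\infty}$. By the Cauchy--Schwarz inequality on $\R^{2+d}$,
\[
\|\nabla_zv\|_{L^\infty}\le C\int|\xi_z|^{1-\alpha}|\widehat{\Pi g}|\,d\xi
\le C\mu^{1-\alpha}\mu^{1+d/4}\sum_{j\le K}\|\partial_\mu^jg\|_{L^2}.
\]

(iii) By scaling we may take $|x|=1$.
In polar coordinates $\varrho=|\xi|$, the part $\varrho\le2$ of the Fourier integral is bounded.
The rest is a sum of integrals with phases $\pm t\varrho^\alpha\pm\varrho$, whose amplitudes are classical symbols of order $\frac{n-1}2-\alpha$ with nonzero leading coefficients.
The only stationary point is $\varrho=\rho$, where $t\varrho^\alpha-\varrho=\nu\rho$ and the second derivative is $-(1-\alpha)/\rho$.
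Away from $\varrho\asymp\rho$, integration by parts gives $O(1)$. For $\varrho\asymp\rho\ge1$, the stationary phase expansion gives the main term.
\end{proof}

\section{Admissible families of free waves}
For $s,q>0$ we define
\[
t(s)=\alpha^{-1}(\mu s)^{1-\alpha},\qquad P_q(s)=s^{\frac n2-\alpha}(q^2+s^2)^{-\frac d4}e^{-\frac{s^2}{2h}}.
\]
A wave of frequency $\mu s$ travels a unit distance in time $t(s)$, and $P_q(s)$ will be its amplitude at the focus. The function
\begin{equation}\label{eq:4.1}
s\,\partial_s\log P_q=7-\alpha+\frac d2\,\frac{q^2}{q^2+s^2}-\frac{s^2}h
\end{equation}
is strictly decreasing in $s$. So $P_q$ has a unique critical point $s_q$, which is its maximum and is non-decreasing in $q$.
From \eqref{eq:4.1} and Lemma \ref{Lemma:3.1} we obtain
\begin{gather}
9<s_q\le\sqrt{nh/2},\qquad \frac2h\le-(\log P_q)''(s_q)\le\frac4h,\label{eq:4.2}\\
s_{\Lambda^2q}\le\Lambda s_q\quad(\Lambda\ge1),\qquad \lim_{q\to0}s_q^2\le7h<1.284\,r_*^2.\label{eq:4.3}
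\end{gather}
For \eqref{eq:4.2} we use $dq^2/(q^2+s_q^2)\le2s_q^2/h$. For the first part of \eqref{eq:4.3}, note that \eqref{eq:4.1} is non-positive when $(q,s)$ is replaced by $(\Lambda^2q,\Lambda s_q)$.

Put $\mathfrak q(q,s)=r_*^2q/(q^2+s^2)$. We have $\mathfrak q\le r_*^2/(2s)<11$ for $s\ge0.7s_q$.
For small $q$, \eqref{eq:4.3} gives $\mathfrak q(q,s_q)\ge q/1.3$ and $\mathfrak q(q,0.75s_q)\ge q/0.73$.
For the other $q\le12$ these quantities are bounded below. Hence we can fix a small $\underline q\in(0,1)$ such that
\begin{equation}\label{eq:4.4}
\begin{aligned}
\mathfrak q(q,s_q)&\ge0.76\,\underline q&&\text{if }\ \underline q\le q\le12,\\
\mathfrak q(q,s)&\ge1.02\,\underline q&&\text{if }\ 0.75\,\underline q\le q\le12\ \text{ and }\ s\le0.75s_q.
\end{aligned}
\end{equation}

A \emph{configuration} is a set of real parameters of one of the following two types.
\begin{itemize}
\item[Type I] (one crest). The only index is $m=0$. We have $t_0=\tau=\delta=\gamma=\eta=0$ and $\underline q\le q\le12$.
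\item[Type II] (a cluster). The indices are the integers $|m|\le\ell$, and
\begin{gather*}
0.75\,\underline q\le q\le12,\quad|\delta|\le1,\quad0.4\le\nu^2\gamma\le1.55,\quad n^{-1}\le\nu\eta\le1,\\
|\tau-\pi r_*^{-\alpha}|\le\mu^{-1/4},\qquad|t_m-m\tau|\le\ell^3/\mu.
\end{gather*}
\end{itemize}
In both cases we set $r_m=1-(m-\delta)\eta/\mu$, $I_m=\{|t-t_m|\le\ell/\mu\}$, $I=\bigcup I_m$, and
\[
Q_m=\gamma(m-\delta)^2+\frac p2\Big(r_*^\sigma(t-t_m)^2+h(r-r_m)^2+h_1\theta^2\Big)+\frac{q\mu}2|y|^2.
\]
Formulas involving $Q_m$ or $(-1)^m$ refer to the component of the tube near $\theta=0$. The other component is determined by symmetry.
We also set $\Theta=1$ and $a_0=0$ for Type I, while for Type II
\[
\Theta(a)=\sum_{m\in\Z}(-1)^me^{-\gamma(m-\delta)^2+i\beta m^2-ima},\qquad
\beta=\begin{cases}0&\text{if }\sigma<1,\\ \pi^2/(4r_*)&\text{if }\sigma=1.\end{cases}
\]

\begin{Lemma}\label{Lemma:4.1}
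For Type II, $|\Theta|$ attains its maximum at exactly one point $a_0$ modulo $2\pi$, and this maximum is nondegenerate.
\end{Lemma}

The proof is in Appendix \ref{section:B}. By compactness the conclusion is uniform in $\gamma$ and $\delta$.
Let $c_0=c_0(n,\sigma)>0$ be the constant in \eqref{eq:6.4} below. We fix $R>3$ such that, for all configurations and $s_q/2\le s\le2s_q$,
\begin{equation}\label{eq:4.5}
e^{3-R}\le c_0P_q(s)|\Theta(a_0)|\le e^{R-3}.
\end{equation}

\begin{Definition}
Let $V_\zeta$, $\zeta\in\mathbb C$, $|\zeta|<R$, be symmetric free waves in $H^\infty$, holomorphic in $\zeta$ and real for real $\zeta$.
The family is \emph{admissible} if, for some configuration and some interval $J=[-T_-,t(1.1s_q)]$ with $\ell^2\le T_-\le p$, the following hold for all $\zeta$.
\begin{itemize}
\item[\rm(A1)] $\|V_\zeta(t)\|_X+\|\partial_tV_\zeta(t)\|_X\le\mu^n$ for $t\in J$.
\item[\rm(A2)] $|V_\zeta|\le1-\ell^{3/2}/p$ on $(J\times\R^n)\setminus(I\times\cT_1)$.
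\item[\rm(A3)] On $I_m\times\cT_3$,
\[
\big|p\big((-1)^mV_0-1\big)+Q_m\big|\le\mu^{-1/4},\qquad\big|p(-1)^m(V_\zeta-V_0)-\zeta\big|\le\varepsilon.
\]
\end{itemize}
\end{Definition}

\begin{Proposition}[One stage of the construction]\label{Proposition:4.3}
Let $p$ be large and odd, and let $V_\zeta$ be admissible.
The solution $u_\zeta$ of \eqref{eq:1.2} with the same data as $V_\zeta$ at $t=-T_-$ exists up to $t=\ell^2$.
It satisfies $|u_\zeta|\le2$ there, and $\|u_\zeta(t_0)\|_{L^\infty}\ge1/2$.

Let $U_\zeta$ be the free wave with the same data as $u_\zeta$ at $t=\ell^2$.
There are real numbers $|\zeta_1|\le R-2$, $c_1\in[\frac12,2]$, $t_*>\ell^2$, $\lambda\asymp\mu$ and a sign
such that \eqref{eq:1.3} transforms $U_{\zeta_1+c_1\zeta/p}$ into an admissible family $V'_\zeta$ of the other type, with $T'_-=\lambda^\alpha(t_*-\ell^2)$.
\end{Proposition}

In the next two sections we fix an admissible family.
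By (A2) and (A3), $|V_\zeta|\le2$. The Gagliardo--Nirenberg inequality and (A1) give $\|\nabla^6V_\zeta\|_{L^\infty}\le C\mu^{6n/(K-n/2)}$. By \eqref{eq:3.2},
\begin{equation}\label{eq:4.6}
|V_\zeta(t,z,y)|\le\mu^{1/10}|z|^6\qquad(t\in J).
\end{equation}

\section{Estimates for the nonlinear term}
We set $f_\zeta=\kappa\chi\mathbf 1_Iu_\zeta^p$, $w_\zeta=W[f_\zeta]$ and
\[
\cR_\zeta=W\big[\mathbf 1_{[-T_-,\ell^2]}\big(\kappa(1-\chi\mathbf 1_I)u_\zeta^p+b\partial_tu_\zeta\big)\big].
\]
Then $V_\zeta+w_\zeta+\cR_\zeta$ equals $u_\zeta$ for $t\le\ell^2$ and $U_\zeta$ for $t\ge\ell^2$.

\begin{Lemma}\label{Lemma:5.1}
The first paragraph of Proposition \ref{Proposition:4.3} holds. For $t\in J$ we have
\begin{gather}
\|\cR_\zeta\|_X+\|\partial_t\cR_\zeta\|_X\le\mu^{-10},\label{eq:5.1}\\
|w_\zeta|\le C\mu^{-2.9}|z|^{-5},\quad\|\partial_t^jw_\zeta\|_{L^\infty}\le\mu^{n/2},\quad\|\nabla^K\partial_t^jw_\zeta\|_{L^2}\le\mu^K,\label{eq:5.2}
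\end{gather}
where $j=0,1$. On $I_m\times\cT_2$,
\begin{equation}\label{eq:5.3}
f_0=(-1)^m\kappa\chi e^{-Q_m}\big(1+O(\mu^{-1/4})\big),\qquad f_\zeta=e^\zeta f_0\big(1+O(\varepsilon)\big).
\end{equation}
\end{Lemma}

\begin{proof}
We omit $\zeta$ and use a continuity argument. Suppose that, up to some time $t\le\ell^2$, the solution exists and satisfies \eqref{eq:5.1} and
\begin{equation}\label{eq:5.4}
\int\|f(t')\|_\cH\,dt'\le\mu^{\alpha-2.9}.
\end{equation}
Then \eqref{eq:5.2} follows from Lemma \ref{Lemma:3.2} (ii), the bound $\|\hat f\|_{L^1}\le C\mu^{n/2}\|f\|_\cH$, and $|\sin(t|\xi|^\alpha)|\le|t||\xi|^\alpha$.
The last inequality and $I\subset[-\ell^2,\ell^2]$ also give
\begin{equation}\label{eq:5.5}
p\|w(t)\|_\cH\le2\ell^2\mu^{\alpha-0.9}\le1.
\end{equation}

We first improve \eqref{eq:5.1}. If $|z|\ge\mu^{-1/10}$, then $|w|\le C\mu^{-2.4}=o(1/p)$.
If $|z|\le\mu^{-1/10}$, then $V=o(1)$ by \eqref{eq:4.6}. Such points are at distance at least $1/2$ from $\cT_2$,
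so Lemma \ref{Lemma:3.2} (iii) gives $|w|\le\ell^C\|f\|_{L^1_{t,x}}=o(1)$.
With (A2) we conclude that $|u|\le2$ everywhere and that $|u|\le1-\ell^{3/2}/(2p)$ outside $I\times\cT_1$.
Thus $|u|^{p-K}\le\exp(-\ell^{3/2}/3)$ on the support of $1-\chi\mathbf 1_I$.
We also know that $\|u\|_X+\|\partial_tu\|_X\le\mu^C$. The chain rule and the Gagliardo--Nirenberg inequality now give
\[
\|(1-\chi\mathbf 1_I)u^p\|_X+b\|\partial_tu\|_X\le\mu^C\exp(-\ell^{3/2}/3).
\]
This is smaller than any power of $1/\mu$. Lemma \ref{Lemma:3.2} (i) therefore improves \eqref{eq:5.1}.

Next we improve \eqref{eq:5.4}. On $I_m\times\cT_3$, write
\[
f=(-1)^m\kappa\chi(1+v/p)^p,\qquad v=v_1+(-1)^mpw,\qquad v_1=p\big((-1)^m(V+\cR)-1\big).
\]
By (A3) and \eqref{eq:5.2}, $|v|+|v_1|\le C\ell^4$ and $\re v\le C$.
By (A1), $\mu^{2+d/4}\|\partial_\mu^Kv_1\|_{L^2}\le C\mu^{4+d/4+n-K/2}\le1$.
Let $\tilde\chi$ be a cut-off function equal to $1$ on $\cT_2$ and supported in $\cT_{5/2}$.
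Interpolation on cubes of unit size in the scaled variables gives $\|\tilde\chi v_1\|_\cH\le\ell^C$. By \eqref{eq:5.5}, also $\|\tilde\chi v\|_\cH\le\ell^C$.
The derivatives of $(1+v/p)^p$ with respect to $v$ are bounded on the range of $v$.
Moser's inequality yields $\|f\|_\cH\le\kappa\ell^C$, and hence
\[
\int\|f\|_\cH\,dt'\le\ell^C\mu^{\alpha-3}.
\]

This closes the continuity argument, so $u$ exists up to $t=\ell^2$.
The same linear estimates give \eqref{eq:5.1} and \eqref{eq:5.2} on all of $J$.
The last bound and Lemma \ref{Lemma:3.2} (ii) show that $p|w|\le\ell^C/\mu=o(\varepsilon)$ on $\cT_3$.
Since $(1+v/p)^p=e^v(1+O(\ell^8/p))$, (A3) gives \eqref{eq:5.3}. It also gives the lower bound at $t_0$.
\end{proof}

\section{Asymptotics of the Duhamel term}
For $t\in J$ with $t\ge\ell^2$, we use the variables $(s,Z,Y)$ and the phase $a(s)$ defined by
\[
t=t(s),\qquad z=Z/\mu,\qquad y=Y/\sqrt\mu,\qquad a(s)=\tau(\mu s)^\alpha-\eta s.
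\]

\begin{Lemma}[The focused wave]\label{Lemma:6.1}
Let $f$ be symmetric with $|f|\le C|f_0|$. Then
\begin{equation}\label{eq:6.1}
|W[f]|\le C(s+\ell^C/\mu)^{\frac n2-\alpha}\langle y\rangle^{\alpha-n}\qquad\text{for }|z|\le1/2.
\end{equation}
If $f$ is real, then on compact subsets of $\{(s,Z,Y):s>0\}$,
\begin{equation}\label{eq:6.2}
W[f]=\re\big(e^{i\nu\mu s}B[f](a(s),s,Z,Y)\big)+O(\mu^{-6}).
\end{equation}
Here $B[f]$ is linear in $f$, invariant under $G_2\times O(d)$, and bounded together with its derivatives.
It is $2\pi$-periodic in $a$, and independent of $a$ for Type I. For real $\zeta$, in every $C^j$ norm,
\begin{align}
B[f_\zeta]&=\Phi(sZ)\,\widetilde B_\zeta(a,s,Y)+O(\ell^C\mu^{-1/2}),\label{eq:6.3}\\
\widetilde B_\zeta&=c_0e^{\zeta+i\vartheta(s)}P_q(s)\Theta(a)\exp\Big(-\frac{isq|Y|^2}{2(q+is)}\Big)+o(1),\label{eq:6.4}
\end{align}
where $\vartheta$ is real with bounded derivatives.
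Finally, there is a fixed compact set $\cK$ such that $|w_\zeta|\le1/4$ if $\zeta$ is real and $(s,Z,Y)\notin\cK$.
\end{Lemma}

\begin{proof}
By \eqref{eq:5.3}, $\|f\|_{L^1_{t,x}}\le C\kappa\mu^{-1}\mu^{-4-d/2}=C\mu^{\alpha-n/2}$.
Lemma \ref{Lemma:3.2} (iii) gives \eqref{eq:6.1}. It also shows that the $O(1)$ term of the kernel contributes $O(\mu^{-6})$.

Let $(t',x')\in I_m\times\cT_2$, and write $x'=(r'\omega,Y'/\sqrt\mu)$ with $|\omega|=1$.
Assume that $s\asymp1$, $|Y|\le C$ and $|Z|\le\mu^{0.45}$. Then
\[
|x-x'|=1+\frac L\mu+O\Big(\frac{\ell^C\langle Z\rangle^2}{\mu^2}\Big),\qquad L=\mu(r'-1)-Z\cdot\omega+\frac12|Y-Y'|^2.
\]
The variable $\rho$ in $E(t-t',x-x')$ equals $\mu s(1-t'/t)^{1/(1-\alpha)}|x-x'|^{-1/\nu}$.
We have $t'=m\tau+O(\ell^3/\mu)$ and $t\ge c\mu^{1/2}$. Taylor's formula gives
\begin{equation}\label{eq:6.5}
\nu\rho=\nu\mu s-ma(s)+\beta_sm^2-s(L+m\eta)+O(\ell^C\langle Z\rangle\mu^{-1/2}),
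\end{equation}
where
\[
\beta_s=\frac{\alpha^2\tau^2}{2(1-\alpha)}(\mu s)^{2\alpha-1}=\beta+o(1).
\]
The amplitude of the kernel is $A_0(\mu s)^{n/2-\alpha}(1+O(\ell^C\mu^{-1/2}))$.
For bounded $Z$, these error bounds also hold for all derivatives in $(s,Z,Y)$.

Write the integral over $I_m\times\cT_2$ of $-f$ against the complex oscillating part of the kernel as $e^{i\nu\mu s-ima(s)}B_m(s,Z,Y)$, and put $B[f]=\sum_me^{-ima}B_m$.
Then \eqref{eq:6.2} holds. The derivative bounds follow from \eqref{eq:6.5} and the Gaussian bound for $f$.

Since $f$ is invariant, we may average the factor $e^{isZ\cdot\omega}$ over $G_2$.
This gives $k(sZ,\omega_j)+O(|Z|\ell^2/\mu)$ on the component of $\cT_2$ near $\omega_j$.
As $f^*=-f$, the two components combine into a multiple of $\Phi(sZ)$. This proves \eqref{eq:6.3}. It also proves
\begin{equation}\label{eq:6.6}
|w_\zeta|\le C|\Phi(sZ)|+o(1)\qquad(s\asymp1,\ |Y|\le C,\ |Z|\le\mu^{0.45}).
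\end{equation}

Now insert \eqref{eq:5.3}. The integrals in $\mu(t'-t_m)$ and $\mu\theta'$ give constants.
The integral in $\mu(r'-r_m)$ gives a constant times $e^{-is\delta\eta}e^{-s^2/2h}$, and the sum over $m$ gives $\Theta(a)$. The remaining integral is
\[
\int_{\R^d}e^{-\frac q2|Y'|^2-\frac{is}2|Y-Y'|^2}dY'=\Big(\frac{2\pi}{q+is}\Big)^{d/2}\exp\Big(-\frac{isq|Y|^2}{2(q+is)}\Big).
\]
This proves \eqref{eq:6.4}, with a constant $c_0>0$ which does not depend on the configuration or on $R$.

It remains to find $\cK$. For $|z|\ge\mu^{-0.55}$ we have $w_\zeta=o(1)$ by \eqref{eq:5.2}. So let $|z|\le\mu^{-0.55}$.
By \eqref{eq:6.1}, $w_\zeta$ is small unless $s\ge c$ and $|y|\le C$.
In that case we replace $f_\zeta$ by the Gaussian in \eqref{eq:5.3}, at the cost of $o(1)$.
Let $|Y|$ be large. The region $|Y'|\ge|Y|/4$ contributes $O(e^{-c|Y|^2})$.
For $|Y'|\le|Y|/2$, the derivative of $\nu\rho$ in $Y'$ in the direction of $Y$ is $\asymp|Y|$, and the second derivative is bounded.
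One integration by parts gives $|w_\zeta|\le C/|Y|+o(1)$.
Finally, for bounded $Y$ and large $|Z|$ we use \eqref{eq:6.6} and the decay of $\Phi$.
\end{proof}

\section{Proofs of Proposition \ref{Proposition:4.3} and Theorem \ref{Theorem:2.1}}
\subsection{Selection of the new crests}
In this subsection $\zeta$ is real, $(s,Z,Y)\in\cK$ and $0\le\theta\le\frac\pi{12}$. Let $F$ be the main term of \eqref{eq:6.2} for $f=f_\zeta$.

Suppose that $a$ lies in a small fixed neighborhood of $a_0+2\pi\Z$.
By Lemmas \ref{Lemma:3.1} and \ref{Lemma:6.1}, $|B[f_\zeta]|$ has a unique and nondegenerate maximum in $(|Z|,\theta,Y)$.
By evenness in $\theta$ and $Y$, it lies at a point $(\hat r(a,s),0,0)$.
Write the value of $B[f_\zeta]$ there as $H(a,s)e^{i\psi(a,s)}$. These functions have bounded derivatives, and in every $C^j$ norm
\begin{equation}\label{eq:7.1}
H=c_0e^\zeta P_q(s)|\Theta(a)|+o(1),\qquad\hat r=r_*/s+O(\ell^C\mu^{-1/2}).
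\end{equation}
We write $H(s)$ and $\hat r(s)$ for the values at $a=a(s)$, and put $\varphi(s)=\nu\mu s+\psi(a(s),s)$.
Then $F=H(s)\cos\varphi(s)$ at $(\hat r(s),0,0)$, and
\begin{equation}\label{eq:7.2}
|F|\le H(s)\Big\{1-c\big(\dist(\varphi(s),\pi\Z)^2+(|Z|-\hat r(s))^2+\theta^2+|Y|^2\big)\Big\}.
\end{equation}
We call $s$ a \emph{crest} if $\varphi(s)\in\pi\Z$.
We now define a frequency $\bar s$, a height $M$, a scale $\lambda$ and a time $t_*$. The parameters of the new configuration carry a prime.

\medskip
\noindent\emph{Case 1: the family is of Type I.}
By \eqref{eq:7.1}, $H(s)$ has a unique and nondegenerate maximum at some $\bar s=s_q+o(1)$.
Put $M=H(\bar s)$ and $\lambda=\mu/\hat r(\bar s)$. Both are continuous in $\zeta$.
Number the crests consecutively as $s^{(m)}$, with $s^{(0)}$ nearest to $\bar s$. Since $d\varphi/ds=\nu\mu+O(1)$, there is $|\delta'|\le1$ with
\[
s^{(m)}=\bar s+\frac{\pi(m-\delta')}{\nu\mu}+O(\ell/p)\qquad(|m|\le\ell).
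\]
Put $t_*=t(s^{(0)})$, $t'_m=\lambda^\alpha(t(s^{(m)})-t_*)$ and
\[
\tau'=\pi\Big(\frac\lambda{\mu\bar s}\Big)^\alpha,\qquad
\eta'=-\frac\pi\nu\,\partial_s\log\hat r(\bar s),\qquad
\gamma'=-\frac{\pi^2}{2\nu^2}\,\partial_s^2\log H(\bar s).
\]
Taylor's formula gives $t'_m=m\tau'+O(\ell^2/\mu)$ and
\begin{equation}\label{eq:7.3}
\frac{\hat r(s^{(m)})}{\hat r(\bar s)}=r'_m+O\Big(\frac{\ell^2}p\Big),\qquad
p\Big(\frac{H(s^{(m)})}M-1\Big)=-\gamma'(m-\delta')^2+O\Big(\frac{\ell^3}\mu\Big).
\end{equation}
By \eqref{eq:7.1}, $\tau'=\pi r_*^{-\alpha}+O(\ell^C\mu^{-1/2})$ and $\nu\eta'=\pi/s_q+o(1)$.
By \eqref{eq:4.2}, $\nu^2\gamma'$ lies within $o(1)$ of $[\pi^2/h,2\pi^2/h]\subset(0.4,1.55)$. So these are parameters of Type II.

\medskip
\noindent\emph{Case 2: the family is of Type II.}
Now $\partial_sa(s)\asymp N$. By Lemma \ref{Lemma:4.1} and \eqref{eq:7.1}, the equation
\[
\partial_aH(\hat a,s)+\frac{\partial_sH(\hat a,s)}{\partial_sa(s)}=0
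\]
has a solution $\hat a(s)=a_0+o(1)$ in every $C^j$ norm. Define $s(l)$ by $a(s)-\hat a(s)=2\pi l$, and put $\varphi_l=\nu\mu s(l)+\psi(\hat a(s(l)),s(l))$.
For integer $l$, the points $s(l)$ are the peaks of $H(s)$, and $d^2H/ds^2\asymp-N^2$ near them.
As long as $s(l)\le0.8s_q$, each peak exceeds the previous one by at least $c/N$, because $P_q'\ge c$.

We need a peak which does not lie halfway between two crests.

\begin{Lemma}\label{Lemma:7.1}
There is an integer $l$ such that, for all real $|\zeta|<R$,
\[
0.7s_q\le s(l)\le0.75s_q,\qquad\dist(\varphi_l,\tfrac\pi2+\pi\Z)\ge c.
\]
\end{Lemma}

\begin{proof}
First let $\zeta=0$. Regard $l$ as a real variable with $0.71s_q\le s(l)\le0.74s_q$, and put $\xi=(2\pi l+a_0)/(\tau N)$.
The equation for $s(l)$ reads $s^\alpha=\xi+(\eta s+o(1))/(\tau N)$. Since $\mu/N\to\infty$, we obtain
\[
\varphi_l=\nu\mu\,\xi^{1/\alpha}+\frac{\nu\mu}{\alpha\tau N}\big(\eta\,\xi^{2/\alpha-1}+o(1)\big),
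\]
where $o(1)$ holds with all derivatives in $\xi$. Let $j=\lfloor1/\alpha\rfloor+1$.
If $1/\alpha\notin\Z$, then $|\partial_\xi^j\varphi_l|\asymp\Lambda:=\mu$.
If $1/\alpha\in\Z$, the first term drops out and $2/\alpha-1\ge j$, so $|\partial_\xi^j\varphi_l|\asymp\Lambda:=\mu/N$.
In both cases $\Lambda\to\infty$ and $\Lambda N^{-j}\to0$.

We can therefore choose an integer step $g=o(N)$ with $g^j\Lambda N^{-j}\asymp1$,
such that the $j$-th difference of $\varphi_l$ with step $g$ has modulus between some constant $c'>0$ and $1$.
If the $j+1$ values involved were all within $2^{-j-1}c'$ of $\frac\pi2+\pi\Z$, this difference would be within $c'/2$ of $\pi\Z$.
That is impossible, so a suitable $l$ exists for $\zeta=0$.

By \eqref{eq:5.3} and linearity, $e^{-\zeta}B[f_\zeta]=B[f_0]+O(\varepsilon)$ in every $C^j$ norm.
As $\zeta$ varies, $\hat a$ thus changes by $O(\varepsilon)$ and $s(l)$ by $O(\varepsilon/N)$.
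So $\varphi_l$ changes by $O(\mu\varepsilon/N)=O(N^{-1/2})$, and the same $l$ works.
\end{proof}

Fix this $l$. For bounded $\varphi-\varphi_l$ we have
\[
H(s)=H(s(l))-c_2N^2p^{-1}(\varphi-\varphi_l)^2(1+o(1)),\qquad c_2\asymp1.
\]
By Lemma \ref{Lemma:7.1}, the crest nearest to $s(l)$ is higher than the other crests of this peak by $cN^2/p$.
Near that crest, $|F|$ is uniformly concave in $(\mu s,|Z|,\theta,Y)$, and its gradient at the crest is $O(N^2/p)$.
It thus has a unique local maximum $M$ nearby, at a point with $\theta=0$ and $Y=0$.
Let $\bar s$ and $\mu/\lambda$ be the values of $s$ and $|Z|$ at this point, and put $t_*=t(\bar s)$.
Again $M$ and $\lambda$ are continuous in $\zeta$.

Earlier peaks are lower by $c/N$. Away from the peaks, $|F|$ is lower by a fixed factor, by Lemma \ref{Lemma:4.1}.
With \eqref{eq:7.2} we conclude that, outside a small fixed neighborhood of the maximum point,
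\begin{equation}\label{eq:7.4}
|F|\le M(1-cN^2/p)\qquad\text{as long as }a(s)\le a(\bar s)+1.8\pi.
\end{equation}

\subsection{Proof of Proposition \ref{Proposition:4.3}}
In both cases
\[
M=c_0e^\zeta P_q(\bar s)|\Theta(a_0)|+o(1),\qquad\lambda=\frac{\mu\bar s}{r_*}\big(1+O(\ell^C\mu^{-1/2})\big).
\]
By \eqref{eq:4.5} and the intermediate value theorem, there is a real $\zeta_1$ with $|\zeta_1|\le R-2$ for which
\begin{equation}\label{eq:7.5}
M=\lambda^{\sigma/(p-1)}\ge1+c\ell/p.
\end{equation}
From now on, $F$, $\bar s$, $M$, $\lambda$, $t_*$ and the primed parameters are taken at $\zeta_1$.
Let $F'$ be the image of $F$ under \eqref{eq:1.3}, with the sign which makes $F'(0,\omega_0,0)$ positive.

\medskip
\noindent\emph{Step 1: the first part of {\rm(A3)}.}
On $\cK$, \eqref{eq:4.6} and \eqref{eq:5.1} give $U_\zeta=w_\zeta+O(\mu^{-5})$. Hence $V'_0=F'+O(\mu^{-5})$ on the image of $\cK$.
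The new variable $y$ is related to $Y$ by $Y=\sqrt\mu\,y/\lambda$.
For $|t|\le\ell^2$, the function $F'$ has bounded derivatives in $(t,z,y/\sqrt\mu)$ near $\Gamma\times\{0\}$. By \eqref{eq:6.3},
\[
F'(t,z,0)=\cos(r_*^\alpha t)\,\Phi(r_*z)+O(\ell^C\mu^{-1/2})\quad\text{in }C^2.
\]
Here we used that $s$ and $a(s)$ change at the rates $O(1/\mu)$ and $O(N/\mu)$ in the new time.

Define $q'$ by $\nabla_y^2F'=-\mu^{-1}q'\,\mathrm{Id}$ at the crest $m=0$ in Case 1, and at the maximum point in Case 2.
Since $\re\frac{isq}{q+is}=\frac{qs^2}{q^2+s^2}$, \eqref{eq:6.4} gives
\begin{equation}\label{eq:7.6}
q'=\mathfrak q(q,\bar s)+o(1).
\end{equation}
If $d=0$, we simply put $q'=\mathfrak q(q,\bar s)$. By \eqref{eq:4.4} and $\mathfrak q<11$, the number $q'$ lies in the range required for the new type.

Now expand $F'$ to second order at each of the selected points.
The spatial gradient vanishes there. The time derivative is $O(\ell/p)$ in Case 1 and zero in Case 2.
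The mixed derivatives involving $\theta$ or $y$ vanish by invariance. Using \eqref{eq:7.3} in Case 1, we find
\[
p\big((-1)^mV_0'-1\big)=-Q'_m+O(\ell^C\mu^{-1/2})\qquad\text{on }I'_m\times\cT_3.
\]

\noindent\emph{Step 2: the second part of {\rm(A3)}.}
The function $f_\zeta(t,x)$ is holomorphic in $\zeta$. Cauchy's estimates and \eqref{eq:5.3} give, for $|\zeta|\le2R$,
\begin{equation}\label{eq:7.7}
f_{\zeta_1+\zeta/p}=f_{\zeta_1}+\frac\zeta p(f_{\zeta_1}+\varepsilon g)+O(p^{-2}|f_0|),
\end{equation}
where $g$ is real and symmetric, and $|g|\le C|f_0|$.
On the sets $I'_m\times\cT_3$, the variables $a(s),s,|Z|,\theta,Y$ are constant up to $o(1)$, and $\nu\mu s=\mathrm{const}+m\pi+o(1)$.
By \eqref{eq:6.2}, the image of $W[g]$ under \eqref{eq:1.3} equals $(-1)^mc_3+o(1)$ there, for a bounded real number $c_3$ independent of $m$.
The remainder in \eqref{eq:7.7} is estimated by \eqref{eq:6.1}. Therefore
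\[
p(-1)^m(V'_\zeta-V'_0)=c_1\zeta(1+\varepsilon c_3)+o(\varepsilon)+O(\ell^4/p).
\]
We choose $c_1=(1+\varepsilon c_3)^{-1}$, and (A3) follows.

\medskip
\noindent\emph{Step 3: the condition {\rm(A2)}.}
We have $T'_-\asymp\mu$. The new interval $J'$ corresponds to the old times
\[
\ell^2\le t\le t_*+\lambda^{-\alpha}t(1.1s_{q'})=t_*(1+O(1/N)),
\]
which lie in $J$. In Case 2 we must check that $J'$ ends before the next peak.
By \eqref{eq:7.6} and $\bar s\ge6.3$, we have $q'\le1.85^2q$. By \eqref{eq:4.3}, $1.1s_{q'}\le1.1\cdot1.85\,s_q\le3\bar s$.
At the end of $J'$ we thus have
\[
a(s)-a(\bar s)=\frac\pi\nu\Big(\frac{1.1s_{q'}}{\bar s}\Big)^{1-\alpha}+o(1)\le\frac{3^{1-\alpha}\alpha}{1-\alpha}\,\pi+o(1)\le\sqrt3\,\pi+o(1),
\]
because $\alpha\le1/2$. So \eqref{eq:7.4} applies on all of $J'$.

We now distinguish three regions, in the old variables.

If $|z|\ge\mu^{-1/10}$, then the old (A2), \eqref{eq:5.1} and \eqref{eq:5.2} give $|U_\zeta|\le1-\ell^{3/2}/p+C\mu^{-2.4}$.
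By \eqref{eq:7.5}, division by $M$ absorbs the last term.

If $|z|\le\mu^{-1/10}$, then \eqref{eq:7.7} and \eqref{eq:6.1} give $w_{\zeta_1+c_1\zeta/p}=w_{\zeta_1}+O(1/p)$.
Outside $\cK$, Lemma \ref{Lemma:6.1} and \eqref{eq:4.6} then give $|V'_\zeta|\le1/4+o(1)$.

On $\cK$ we have $V'_\zeta=F'+O(1/p)$. Moreover $|F'|\le1-c\ell^2/p$ outside $I'\times\cT_1$.
In Case 1 this follows from \eqref{eq:7.2} and $H(s)\le M(1-c(s-\bar s)^2)$.
In Case 2 it follows from \eqref{eq:7.4} and the uniform concavity near the maximum. This proves (A2).

\medskip
\noindent\emph{Step 4: the condition {\rm(A1)}.}
The preceding steps give $|V'_\zeta|\le2$. By the old (A1), \eqref{eq:5.1}, \eqref{eq:5.2} and scaling,
\[
\|\partial_tV'_\zeta\|_{L^\infty}\le2\lambda^{-\alpha}\mu^n,\qquad
\|\nabla^K\partial_t^jV'_\zeta\|_{L^2}\le2\lambda^{n/2-K}\mu^K\le C\mu^{n/2}\quad(j=0,1).
\]
The sum of these bounds is $o(\mu^n)$. This completes the proof.\qed

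\subsection{Proof of Theorem \ref{Theorem:2.1}}
Take the configuration of Type I with $q=1$.
Let $g\in C_c^\infty(\R^n)$ be the symmetric function which equals $\kappa\chi\int_{I_0}e^{-Q_0}dt$ for $0\le\theta\le\frac\pi{12}$.
The free waves $U_\zeta=-e^\zeta S(t)g$ equal $W[f_\zeta]$ for $t>0$, where $f_\zeta$ is $e^\zeta g$ times the Dirac mass at $t=0$.
The bounds \eqref{eq:5.2} and Lemma \ref{Lemma:6.1} hold for this source and all $t>0$ in $J$, since their proofs use only its integral in time.
So the last two subsections apply with $V_\zeta=\cR_\zeta=0$ and with the starting time $\ell^2$ replaced by $0$.
They give an admissible family whose data at $-T_-$ are rescalings of $(0,-e^\zeta g)$.

We now apply Proposition \ref{Proposition:4.3} repeatedly. All constants are independent of the stage, so a single $p_0$ suffices.
Each map $\zeta\mapsto\zeta_1+c_1\zeta/p$ sends $[-R,R]$ into $[1-R,R-1]$.
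The images of $[-R,R]$ under the successive compositions form a nested sequence of compact intervals. Let $\zeta_\infty$ be their common point.
Let $\tilde u$ be the real solution of \eqref{eq:1.2} with data $(0,-e^{\zeta_\infty}g)$.
By construction, $\tilde u$ passes through all the stages.

Let $\Lambda_j$ be the product of the first $j$ scale factors, so that $\Lambda_{j+1}\asymp\mu\Lambda_j$.
The $j$-th stage lasts at most $2p\Lambda_j^{-\alpha}$. Hence the stages accumulate at a finite time $T$. During the $j$-th stage,
\[
T-t\le4p\Lambda_j^{-\alpha},\qquad\|\tilde u(t)\|_{L^\infty}\le2\Lambda_j^{\sigma/(p-1)}.
\]
At the time which corresponds to $t_0$, we have $T-t\ge\Lambda_j^{-\alpha}$ and $\|\tilde u(t)\|_{L^\infty}\ge\frac12\Lambda_j^{\sigma/(p-1)}$.
Thus $T$ is the maximal existence time, and \eqref{eq:2.1} holds for $\tilde u$.

Finally, let $b\ge0$ be the coefficient in \eqref{eq:1.1}. Take $\Lambda\ge1$ so large that $b\Lambda^{-\alpha}\le e^{-\mu}$,
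and let $\tilde u$ be the solution above for the coefficient $b\Lambda^{-\alpha}$. Then
\[
u(t,x)=(\kappa\Lambda^\sigma)^{\frac1{p-1}}\,\tilde u(\Lambda^\alpha t,\Lambda x)
\]
solves \eqref{eq:1.1} and satisfies \eqref{eq:2.1}.
Its initial velocity is supported in $\Lambda^{-1}\operatorname{supp}g$. Since $|\zeta_\infty|\le R$,
\[
\|u_1\|_{H^{s-\alpha}}\le C(n,\sigma,p,s)\,\Lambda^{\frac\sigma{p-1}+\max(s,\alpha)-\frac n2},
\]
which tends to zero as $\Lambda\to\infty$.\qed

\appendix
\section{Proof of Lemma \ref{Lemma:3.1}}\label{section:A}
By the Jacobi--Anger expansion, the sum in \eqref{eq:3.1} equals
\[
24\sum_{l\ge1}(-1)^lJ_{6l}(rr')\sin6l\theta\,\sin6l\theta'.
\]
The terms with odd $l$ cancel in $k(\cdot,\omega_0)-k(\cdot,\omega_1)$. This difference is therefore a nonzero multiple of
\[
\Phi_1=r^{-6}\sum_{j\ge1}j^2J_{12j}(r)\frac{\sin12j\theta}{2j\sin6\theta}.
\]
Each angular factor has modulus at most $1$ and equals $1$ at $\theta=0$. The first one is $\cos6\theta$. Put $\phi(r)=\Phi_1(r,0)$.

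We use the following facts about Bessel functions (see \cite{Wat}; the numerical ones can be checked from the power series).
We have $|J_m(r)|\le(r/2)^m/m!$ and $|J_{12}|<0.3$.
The first positive zero of $J_{12}$ is $16.69\ldots$, so $J_m>0$ on $(0,14]$ for $m\ge12$.
Also $J_{12}(11)\approx0.1216$ and $J_{12}(14)\approx0.2855$. As $J_{12}$ has only one critical point before its first positive zero, $J_{12}>0.12$ on $[11,14]$.
In particular $\phi(11)>6.7\cdot10^{-8}$.

\medskip
\noindent\emph{Large $r$.} Parseval's identity for $\partial_\theta^3e^{ir\sin\theta}$ gives
\[
\sum_{m\in\Z}m^6J_m(r)^2=\tfrac5{16}r^6+\tfrac{15}8r^4+\tfrac12r^2\le0.32\,r^6\qquad(r\ge17).
\]
By the Cauchy--Schwarz inequality, $|\Phi_1|\le0.52\,(12r)^{-3}<6.2\cdot10^{-8}$ for $r\ge17$.
For $14\le r\le17$ we have $|J_{24}|<0.033$, so $|\Phi_1|\le0.44\cdot14^{-6}<5.9\cdot10^{-8}$.
The maximum is thus attained in $r<14$, where all $J_{12j}$ are positive. Hence it lies on $\theta=0$, and $h_1>0$.

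\medskip
\noindent\emph{The range $r\le14$.} The ratios $x_m=rJ_{m+1}/J_m$ satisfy $x_m=r^2/(2m+2-x_{m+1})$ and tend to zero as $m\to\infty$. Moreover
\[
r^7\phi'=\sum_jj^2(12j-6-x_{12j})J_{12j}.
\]
For $r\le11$, downward induction gives $x_m\le5.5$ for $m\ge13$ and $x_{12}\le121/20.5<6$. So $\phi'>0$ on $(0,11]$.
At $r=11.5$ we have $x_{12}\ge r^2/(26-r^2/28)>6.2$ and $J_{24}<2.8\cdot10^{-6}$, so $\phi'(11.5)<0$.

At a critical point of $\phi$, Bessel's equation gives
\[
-\frac{r^2\phi''}\phi=r^2-108-\epsilon(r),\qquad\epsilon(r)=144\,\frac{\sum j^2(j^2-1)J_{12j}}{\sum j^2J_{12j}}.
\]
The bounds above give $0\le\epsilon\le4.5$ on $[11,14]$ and $\epsilon<0.1$ on $[11,11.5]$.
So every critical point in $[11,14]$ is a strict local maximum. There is thus exactly one, $r_*\in(11,11.5)$, and $12.9<h\le r_*^2-108$.\qed

\section{Proof of Lemma \ref{Lemma:4.1}}\label{section:B}
If $\sigma<1$, all Fourier coefficients of $\Theta(a+\pi)$ are positive, and the assertion holds with $a_0=\pi$.

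Let $\sigma=1$, so that $0.4\le\gamma\le1.55$ and $0<\beta<0.23$. Put $\varkappa=\frac1{4(\gamma-i\beta)}$ and $\varkappa_1=\re\varkappa$.
Then $\varkappa_1\ge0.15$ and $|\varkappa|^2\le1.34\varkappa_1^2$.
After a translation in $a$, Poisson's formula shows that $|\Theta|$ is a constant multiple of the modulus of
\[
\Theta_1(a)=\sum_{j\in\Z}\epsilon_je^{-\varkappa(a-2\pi j)^2}=e^{-\varkappa a^2}(1+\varrho(a)),\qquad
\varrho=\sum_{j\ne0}\epsilon_je^{-4\pi\varkappa j(\pi j-a)},
\]
where $|\epsilon_j|=1$ and $\epsilon_0=1$. For $|a|\le1$ we have
\[
\sum_{j\ne0}j^2e^{-4\pi\varkappa_1j(\pi j-a)}\le1.03\,e^{-26.9\varkappa_1}<0.02.
\]
Hence $|\varrho|<0.02$ and
\[
|\varrho''|\le16\pi^2\cdot1.34\cdot1.03\,\varkappa_1^2e^{-26.9\varkappa_1}\le0.6\varkappa_1,\qquad|\varrho'|^2\le0.012\varkappa_1.
\]
It follows that $(\log|\Theta_1|)''\le-\varkappa_1$ on $[-1,1]$, and that $|\Theta_1(0)|>0.98$.
The periodic heat kernel $\sum_je^{-\varkappa_1(a-2\pi j)^2}$ decreases on $[0,\pi]$.
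So $|\Theta_1(a)|\le1.02\,e^{-\varkappa_1}<0.9$ for $1\le|a|\le\pi$. The lemma follows.\qed

\end{document}
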